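\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\opt}{opt}

\title{Competitive Top Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Top trees support link, cut and expose in $O(\log n)$ time, although many sequences of operations need far less. We give a deterministic online top tree that keeps the $O(\log n)$ amortized bound and is, on every sequence, within a factor $O(\log\Delta+\log\log\log n)$ of the best offline top tree, where $\Delta$ is the maximum degree. This ratio is optimal whenever $\Delta\ge(\log\log n)^{\Omega(1)}$. To our knowledge, no ratio $o(\log n)$ was known in the presence of links and cuts, even when every tree is a path.
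\end{abstract}

\section{Introduction}

Algorithms for dynamic graphs often maintain a spanning forest together with information about its paths and subtrees~\cite{HLT01,HNRS25}. A standard tool for this is the \emph{top tree}~\cite{AHLT05}, which arranges the edges of a tree in a binary hierarchy of \emph{clusters}. The application stores a summary in each cluster, and computes a new summary whenever a cluster is created.

Each operation can be carried out in $O(\log n)$ time, either in the worst case~\cite{AHLT05} or amortized, as in the self-adjusting top trees of Tarjan and Werneck~\cite{TW05} and the splay top trees of Holm, Rotenberg and Ryhl~\cite{HRR23}. This is optimal for the hardest sequences of operations~\cite{PD06}. Other sequences need only a constant number of new clusters per operation, and one would like a self-adjusting structure to exploit this without being told.

To make this precise, let $\OPT(X)$ be the number of operations in a sequence $X$ plus the least number of clusters that must be created to serve it, when $X$ is known in advance. The bounds above give a running time of $O(\log n)\cdot\OPT(X)$. We prove the following.

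\begin{theorem}\label{thm:main}
There is a deterministic online top tree, using $O(n)$ space and initialization time, that serves every sequence $X$ of $m$ \texttt{link}, \texttt{cut}, \texttt{expose} and \texttt{deexpose} operations on an initially edgeless $n$-vertex forest in time
\[
O\bigl(\min\{\,m\log n,\ (\log\Delta+\log\log\log n)\cdot\OPT(X)\,\}\bigr),
\]
where $\Delta$ is the largest degree that occurs.
\end{theorem}

A simple argument (Theorem~\ref{thm:lower}) shows that every online top tree, even a randomized one, has competitive ratio $\Omega(\log\Delta)$. The optimal ratio is therefore $\Theta(\log\Delta)$ for all $\Delta\ge(\log\log n)^{\varepsilon}$, for any fixed $\varepsilon>0$. For smaller degrees we fall short of a tight bound by the term $\log\log\log n$. Removing it would give a dynamically optimal binary search tree, which is an open problem. Our bounds are amortized, and the structure is more involved than a splay top tree.

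Competitive search trees in the style of Tango trees~\cite{DHIP07} are built around a fixed reference tree. Links and cuts leave nothing fixed, so we instead decompose each path according to the order in which its parts were joined. This decomposition consists of \emph{chains}, which are themselves sequences that are split and joined, and we decompose them in the same way once more. The main step (Lemma~\ref{lem:two}) shows that even the second layer changes only $O(\OPT(X))$ times. Each change then takes $O(\log\log\log n)$ amortized time.

\paragraph{Related work.}
On a fixed path, a top tree is essentially a binary search tree. Splay trees are conjectured to be $O(1)$-competitive~\cite{ST85}, but the best ratio in the literature for any binary search tree is $O(\log\log n)$~\cite{DHIP07}; see~\cite{Iac26} for a current account. Greedy was recently shown to attain this ratio~\cite{Lew26}, and splay trees to come close to it~\cite{CHH26}. For the related model of search trees on a fixed tree, Bose et al.~\cite{BCIKL20} obtain ratio $O(\log\log n)$, and Berendsohn and Kozma~\cite{BK22} prove static optimality. None of these competitive bounds allows links and cuts. In a different direction, UFO trees~\cite{UFO26} are dynamic trees that benefit from a small diameter. On a star, a top tree is an unordered binary tree, and dynamic optimality is known to fail for such trees~\cite{Fre11,MPWZ19}.

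We use several known ideas. Our decomposition is the move-to-root tree of Allen and Munro~\cite{AM78}, extended to splits and joins. The number of changes to the first layer corresponds to Wilber's funnel bound~\cite{Wil89}, which on its own cannot give a ratio $o(\log\log n)$~\cite{CQW26}. The stamps in our analysis are the one-sided, or signed, greedy process of Demaine et al.~\cite{DHIKP09}. We pass from paths to trees using solid paths~\cite{ST83} and rake trees~\cite{TW05}.

\paragraph{Overview of paper.}
Section~\ref{sec:overview} defines the cost model and the layers of the data structure. Section~\ref{sec:chains} introduces chains, and Section~\ref{sec:count} bounds how often they change. Section~\ref{sec:runs} shows how to store short sequences, and Section~\ref{sec:flatten} shows how to keep the chains short. Section~\ref{sec:external} builds the top tree and proves Theorem~\ref{thm:main}. Section~\ref{sec:lower} contains the lower bound.

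\section{Overview of the data structure}\label{sec:overview}

Throughout, $\log x$ means $\max\{1,\log_2x\}$.

\subsection{External operations}

We use the interface of~\cite{HRR23}. The operations \texttt{expose} and \texttt{deexpose} mark and unmark a vertex, and a tree has at most two exposed vertices. The operations \texttt{link} and \texttt{cut} insert and delete an edge, and the trees involved must have no exposed vertices.

Let $C$ be a nonempty connected set of edges. A vertex incident to $C$ is a \emph{boundary vertex} of $C$ if it is exposed or has an edge outside $C$. Otherwise it is \emph{interior}. We call $C$ a \emph{cluster} if it has at most two boundary vertices. A \emph{top tree} is a full binary tree whose leaves are the edges of a tree of the forest, such that the leaves below each node form a cluster.

An \emph{execution} serves an operation in three steps. It destroys some nodes, each at a time when it is a root. The operation then takes effect. Finally, it creates leaves and parents of pairs of roots until every tree with an edge has a top tree. A node that is \emph{kept} through the operation must have the same edges and the same boundary vertices before and after. The \emph{cost} is the number of operations plus the number of nodes created, and $\OPT(X)$ is the least cost of an execution of $X$.

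\subsection{Strings}

A \emph{string} is a nonempty sequence of distinct \emph{items}, identified with its reverse. Between neighboring items there is a \emph{joint}, and a \emph{factor} is a contiguous part of a string. We may \emph{make} or \emph{discard} a one-item string. We may \emph{join} two strings at given ends, which creates a new joint, and \emph{split} a string at a joint, which deletes that joint for good. An \emph{instance} $I$ is a sequence of $|I|$ such operations, starting with no strings.

A \emph{parse} of a string or factor is a full binary tree whose leaves are its items in order. A node \emph{contains} the joints between its leaves, and its \emph{middle joint} is the one between its children. An execution of $I$ may destroy roots and create parents of neighboring roots at any time, subject to two rules. No node may contain a joint when that joint is split. After each operation, and before the next, there must be a moment when every string has a parse. The cost is $|I|$ plus the number of nodes created, and $\opt(I)$ is the least cost.

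\begin{lemma}\label{lem:batch}
Suppose that some strings are divided into $r$ factors, each with a parse. Any sequence of splits between the factors, followed by any sequence of joins, can be executed at cost $O(r)$ without changing these $r$ parses.
\end{lemma}
\begin{proof}
Combine the factors of each string into a parse with the first joint to be split at the root, and recursively so on both sides. Each split then destroys one root, and each join creates one.
\end{proof}

Our online algorithms change only the strings involved in an operation. Nodes have parent pointers, each joint points to the node of which it is the middle joint, and the end items of a string have access to the root of its parse. Each node stores its two end items, so no orientation has to be stored.

\subsection{Structure}

The data structure has four layers.
\begin{enumerate}
\item The forest is divided into solid paths, which are strings of fewer than $n$ items.
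\item The Cartesian tree of each solid path is divided into chains, which we keep at length $O(\log^4n)$.
\item The Cartesian tree of each such chain is again divided into chains.
\item These last chains are stored in balanced trees.
\end{enumerate}
The parses of each layer are assembled into parses for the layer above, and finally into a top tree.

\section{Cartesian trees and chains}\label{sec:chains}

The \emph{Cartesian tree} of a string is the parse in which the middle joint of every node is the newest joint that the node contains. We identify its internal nodes with their middle joints, and call its edges \emph{arcs}. An arc $(w,x)$ goes from a parent $w$ to a child $x$. Its \emph{span} is the part of the string from $w$ to $x$, inclusive, and its \emph{block} is the set of items in the span.

If we read the string in a fixed direction, every arc is a left arc or a right arc. Two arcs $(w,x)$ and $(x,y)$ are \emph{consecutive} if they go to the same side, which does not depend on the direction. A \emph{chain} is a maximal sequence of consecutive arcs. We regard it as a string whose items are arcs, and whose joints sit at its inner nodes.

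The blocks of a chain that starts at $x$ partition the items in one subtree of $x$, in order. If $x$ is an item, the block of $(w,x)$ is $\{x\}$. Otherwise it is the subtree of $x$ that faces $w$, and we say that the chain leading from $x$ into this subtree \emph{hangs} from $(w,x)$.

A join adds a root and two arcs. A split at $p$ removes exactly the arcs whose spans contain $p$. These are the at most three arcs incident to $p$, and the arcs that \emph{straddle} $p$, meaning that their ends are on opposite sides of $p$. The straddling arcs are those after which the path from the root to $p$ changes direction, so they are alternately left and right arcs.

Let $(w_1,x_1),\dots,(w_r,x_r)$ be the removed arcs on this path, from the top, so that $x_r=p$. The split adds the arcs $(w_i,x_{i+1})$ for $i\le r-2$. It also connects each of $w_{r-1}$ and $w_r$, if present, to the child of $p$ on its own side. A split only removes nodes from subtrees, so it increases no depth and no subtree size.

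An instance $I$ thus gives rise to a \emph{derived instance} $I'$, whose strings are the chains. Each split or join of $I$ is translated as follows:

\begin{verbatim}
fn update_chains(removed_arcs, added_arcs) {
    for each chain with a removed arc {
        // It has one removed arc, or two consecutive ones.
        split it at each joint next to a removed arc, from the top down
        discard the removed arcs
    }
    make an item for each added arc
    join the newly consecutive arcs, from the top down in each chain
}
\end{verbatim}

Every arc causes $O(1)$ operations of $I'$ during its life.

\begin{lemma}\label{lem:compose}
If $I'$ can be served online in time $t$, then $I$ can be served online in time $O(|I|+t)$.
\end{lemma}
\begin{proof}
Store the Cartesian trees explicitly, and run the algorithm for $I'$. For a string with at least two items, the root of its parse has as children the parses of the two chains that start at the Cartesian root. In these, each arc is replaced by its item or, recursively, by the parse of the chain that hangs from it.

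While an arc exists, no joint in its span is split, so the chains inside its block take part in no operation. Hence every node kept by the algorithm for $I'$ remains valid, and we create only $O(1)$ further nodes per operation.

To find the arcs that straddle $p$, climb from the node whose middle joint is $p$. They are the arcs at which the climb passes from one chain to another. Every node visited contains $p$ and is about to be destroyed, so its creation pays for the visit.
\end{proof}

\section{Counting arcs}\label{sec:count}

We show that $I'$ and $I''=(I')'$ both have length $O(\opt(I))$.

\subsection{Stamps}

For the analysis, keep two copies of every string, one for each reading direction. Time is measured in operations of $I$. In each copy, every joint $u$ has a \emph{stamp} $\theta(u)$, and to \emph{stamp} $u$ is to set $\theta(u)$ to the current time. A join stamps the new joint. A split simultaneously stamps those joints of the left part whose stamps are strictly larger than all stamps to their right in that part.

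\begin{lemma}\label{lem:stamps}
Joints are stamped at most $4\opt(I)$ times in total.
\end{lemma}
\begin{proof}
Fix an optimal execution. A \emph{partition} of a node divides the joints that it contains into two nonempty sides, either just before or just after its middle joint. It is a \emph{descent} if the largest stamp on its left side is strictly larger than the largest on its right side. Creating a node adds at most two descents in each copy. A join changes no descent, since no node contains the new joint.

For a split, do the stamping at the next moment when every string has a parse. No partition becomes a descent, because one with a newly stamped joint on its left side was a descent already.

Now let $u<v$ be two successive joints among those stamped. The lowest node containing both has a partition between them. This was a descent, since $u$ is on its left side. It is no longer one, since both sides now contain the current time. Different pairs $u,v$ give different partitions, so a split that stamps $k$ joints removes at least $k-1$ descents. The total number of stampings is thus at most $2|I|$ plus four times the number of nodes created.
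\end{proof}

\begin{lemma}\label{lem:shield}
The following hold in each reading direction.
\begin{enumerate}
\item[(a)] Suppose that $y$ was stamped at time $s$, that $u$ was then to the left of $y$ in the same string, and that no joint from $u$ to $y$ has been split since. Then $\theta(u)\le s$.
\item[(b)] If $(w,x)$ is a right arc and $x$ is a joint, then every joint strictly between $w$ and $x$ has stamp at most the creation time of $x$.
\item[(c)] An operation that adds a right arc $(w,x)$ stamps $w$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), we have $\theta(u)\le\theta(y)$ from time $s$ on, so $u$ is not stamped again. In (b), the joints in question are older than $x$, so (a) applies to the stamp that $x$ received when it was created.

Part (c) is clear for a join. In a split at $p$, the joint $w$ has lost a right arc $(w,x_0)$ with $w<p\le x_0$. Since $x_0$ is older than $w$, part (b) shows that all joints between $w$ and $p$ have smaller stamps than $w$.
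\end{proof}

\subsection{The second layer}

\begin{lemma}\label{lem:two}
For every instance $I$, we have $|I'|+|I''|=O(\opt(I))$.
\end{lemma}
\begin{proof}
Every arc is a right arc in one of the two directions. Lemmas~\ref{lem:stamps} and~\ref{lem:shield}(c) therefore give $|I'|=O(\opt(I))$.

A join adds two arcs, and a split adds fewer arcs than it removes. So to bound $|I''|$, it suffices to count the arcs removed from the Cartesian trees of the chains. Read each chain from top to bottom. Splitting it at a joint straddled by $k$ right arcs removes at most $2k+4$ arcs, and $k=0$ if the joint is next to an end item.

Consider a split of $I$ at $p$, and a chain whose topmost removed arc is $(w,x)$. Among the splits that \texttt{update\_chains} makes in this chain, only one at $w$ can have $k>0$. Read the original string in the direction in which the chain consists of right arcs. We claim that the split at $p$ stamps the upper ends of at least $k-1$ arcs of this chain. Each joint is the upper end of only one right arc, so the claim and Lemma~\ref{lem:stamps} finish the proof.

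For an inner node $v$ of the chain, let $v^-$ be the node just above it, and let $s(v)$ be the time when the chain's joint at $v$ was created. One of the two arcs at $v$ was added at that time, so by Lemma~\ref{lem:shield}(c),
\begin{equation}\label{eq:anchor}
\text{$v^-$ or $v$ was stamped at time $s(v)$.}
\end{equation}
Let $(a_1,b_1),\dots,(a_k,b_k)$ be the right arcs that straddle $w$ in the Cartesian tree of the chain, outermost first. Their ends sit at inner nodes of the chain, and in the original string
\[
a_1<\dots<a_k<w<p\le x\le b_k<\dots<b_1 .
\]
Fix $i<k$, and write $a=a_i$ and $b=b_i$. Then $b^-\ge p$.

The chain's joints between $a$ and $b$ are older than its joint at $b$. Hence all its arcs from $a$ to $b$ have existed since time $s(b)$, and no joint of the original string from $a$ to $b$ has been split since then. By~\eqref{eq:anchor} for $b$ and Lemma~\ref{lem:shield}(a), just before the present split,
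\begin{equation}\label{eq:low}
\theta(u)\le s(b)\qquad\text{for all joints $u$ with $a\le u<p$.}
\end{equation}
By Lemma~\ref{lem:shield}(b), the joints strictly between $a^-$ and $a$ have stamps at most $\theta(a)$, and so also at most $s(b)$.

The chain's joint at $a$ is newer than its joint at $b$. Joins made at the same time are made from the top down, so $s(a)>s(b)$. By~\eqref{eq:anchor}, one of $a^-$ and $a$ has a stamp larger than $s(b)$, and by~\eqref{eq:low} it is $a^-$. Thus $\theta(a^-)$ exceeds every stamp between $a^-$ and $p$, and the split stamps $a^-$. This proves the claim.
\end{proof}

\section{Storing short strings}\label{sec:runs}

This section provides the two lowest layers.

\begin{lemma}\label{lem:short}
An instance $J$ whose strings have at most $\ell$ items can be served online in time $O(|J|+|J'|\log\log\ell)$.
\end{lemma}

By Lemma~\ref{lem:compose}, we need to serve $J'$ in time $O(|J'|\log\log\ell)$. Let $\lambda=\lceil\log\ell\rceil$. We divide each chain into $O(\lambda)$ runs, in such a way that a run is usually broken near one of its ends. The accounting by levels is in the spirit of~\cite{HLT01}.

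\subsection{Levels and runs}

The \emph{size} of an arc $(w,x)$ is the number of items in the subtree of $x$. It never increases, and sizes strictly decrease down a chain. Each parse node stores the total number of items in its blocks, so the size of the top arc of a chain is available at the root of its parse.

Every arc has a \emph{level} in $\{0,\dots,\lambda\}$, and an arc of level $j$ has size at most $2^j$. Each chain is divided into \emph{runs} of equal level, with levels strictly decreasing from run to run. A new arc is a run of level $\lambda$. A split inside a run \emph{breaks} it in two. There are two further rules.

\begin{description}
\item[Demotion.] Suppose that a split of $J$ removes arcs from a run of level $j$, and leaves nonempty parts $U$ above and $D$ below. Then $j\ge1$. If the top arc of $D$ has size at most $2^{j-1}$, give $D$ level $j-1$. Otherwise, give $U$ level $j-1$. This is allowed because $U$ and $D$ end up in different strings of $J$, so every arc of $U$ has lost more than $2^{j-1}$ items.
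\item[Merging.] After a demotion or a join, while some run is directly above a run of equal or higher level, merge the two at the level of the upper one. This is allowed because sizes decrease down a chain.
\end{description}

Each operation of $J'$ adds at most one run, so there are $O(|J'|)$ breaks and merges. Levels never increase, so arcs are demoted at most $\lambda|J'|$ times in total.

Define the \emph{width} of a break as the number of arcs on its shorter side. The break just below $U$ has width at most $\min\{|U|,|D|\}+2$, and it comes with the demotion of at least $\min\{|U|,|D|\}$ arcs. All other breaks have width at most $2$. The total width is therefore $O(\lambda|J'|)$.

\subsection{Representing a run}

We use leaf-oriented AVL trees, which can be split and concatenated in time logarithmic in their sizes~\cite[Section~6.2.3]{Knu98}. Let $B=\lambda^2$. A \emph{small} run is one AVL tree with at most $8B$ arcs. A \emph{large} run consists of three AVL trees, its head, middle and tail, where the head and tail each have between $B$ and $3B$ arcs. The parse of a chain is an AVL tree over its runs, with the trees of the runs attached below.

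To \emph{reset} a run, make it small if it has at most $5B$ arcs. Otherwise make it large, with exactly $2B$ arcs in each of the head and tail. This takes $O(\lambda)$ time.

A break of width less than $B$ takes place in a small run, a head or a tail, and the shorter side becomes a small run. A merge that involves a small run concatenates it with the other small run, or with a head or tail. These steps take $O(\log\lambda)$ time, including the update to the tree over the runs. In three cases we spend $O(\lambda)$ time and reset the resulting runs:
\begin{enumerate}
\item a break of width at least $B$;
\item a merge of two large runs;
\item a step that leaves a small run, head or tail outside its permitted range.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:short}]
Give a small run potential equal to its length, and a large run potential
\[
6B+\bigl||\text{head}|-2B\bigr|+\bigl||\text{tail}|-2B\bigr|.
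\]
A run that has just been reset has potential at most $6B$. A new arc adds $1$, a break of width $s$ adds at most $12s$, and a merge adds nothing. Cases 2 and 3 each release at least $B$, and case 1 has width at least $B$. So the three cases occur $O(\lambda|J'|/B)$ times, and take $O(|J'|)$ time in total.
\end{proof}

\section{Flattening}\label{sec:flatten}

To apply Lemma~\ref{lem:short} to $I'$, we need the chains to be short. Let the strings of $I$ have at most $n$ items. In this section, let $\lambda=\lceil\log n\rceil$ and $L=10\lambda^4$. The \emph{distance} between two joints is the number of items between them. Whenever a join of $I$ produces a Cartesian tree of height more than $2L$, we call the following:

\begin{verbatim}
fn flatten(string) {
    pieces = [string]
    while the Cartesian tree of some piece has height > L {
        p = the parent of a deepest item in that tree
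        split the piece at p, and at the joints at distances
            1, 2, 3, 4, 6, 8, 12, 16, 24, ... on either side of p
    }
    join the pieces in their original order, by rounds of pairing neighbors
}
\end{verbatim}

The resulting height is at most $L+\lambda\le2L$, so no height ever exceeds $2L+1$. Let $I^+$ be $I$ with these extra operations inserted. In later operations, each rejoined joint stands in for the one that it replaced.

\begin{lemma}\label{lem:few}
There are at most $|I|/\lambda^2$ extra splits.
\end{lemma}
\begin{proof}
Let $\Psi$ be the sum, over all joints, of $\log_2$ of the number of items below the joint in its Cartesian tree. A join adds at most $\lambda$ to $\Psi$, and a split increases no term.

An iteration of the loop makes at most $5\lambda$ splits. Consider the more than $L$ joints on the path from the root to $p$. Each is either split, and its term of at least $1$ disappears, or lies at a distance $\delta$ from $p$ strictly between two successive listed distances $d<d'$. In the second case, its subtree had at least $\delta$ items, and now has at most $d'-d\le\delta/2$. So the iteration decreases $\Psi$ by at least $L$.

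With $k$ extra splits and $k$ extra joins, this gives $kL/(5\lambda)\le(|I|+k)\lambda$. Thus $k(2\lambda^2-1)\le|I|$.
\end{proof}

To show that the extra operations do not hurt the optimum, we first balance it. Similar normal forms are known for binary search trees~\cite{BCFL12,CHH26}.

\begin{lemma}\label{lem:plus}
$\opt(I^+)=O(\opt(I))$.
\end{lemma}
\begin{proof}
For each node $N$ of an optimal execution of $I$, we define another parse $R(N)$ of the same factor. Follow larger children from $N$ down to an item $x$. The smaller children met on the way form two stacks, one on each side of $x$, with the outermost entry on top. Then $R(N)$ combines $x$ and the two stacks using at most two nodes.

A stack is stored in the skew-binary form of Myers~\cite{Mye83}, as a comb of \emph{packets} with the outermost packet nearest the root. To push $M$, check whether the two outermost packets have equally many entries. If so, combine them with $R(M)$ into one packet. Otherwise, let $R(M)$ be a new packet. Packet sizes have the form $2^i-1$, and only the two outermost can be equal. Hence every entry has depth $O(\lambda)$ in its stack. A path from the root passes through at most $\lambda$ stacks, so $R(N)$ has height $O(\lambda^2)$.

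If $N$ has children $A$ and $B$, we can pass between $R(N)$ and the pair $R(A),R(B)$ by destroying and creating $O(1)$ nodes. Keeping $R(N)$ for every root $N$ therefore gives an execution of $I$ of cost $O(\opt(I))$ and height $O(\lambda^2)$.

To execute a call to \texttt{flatten} with $j$ splits, destroy the $O(j\lambda^2)$ nodes that contain these joints, apply Lemma~\ref{lem:batch}, and restore the previous shape. By Lemma~\ref{lem:few}, this adds $O(|I|)$ in total.
\end{proof}

\begin{theorem}\label{thm:strings}
An instance $I$ whose strings have at most $n$ items can be served online, in linear space, in time $O(\opt(I)\log\log\log n)$.
\end{theorem}
\begin{proof}
The strings of $J=(I^+)'$ have at most $2L+1$ items. By Lemmas~\ref{lem:compose} and~\ref{lem:short}, we can serve $I^+$ in time $O(|I^+|+|J|+|J'|\log\log L)$. By Lemmas~\ref{lem:two} and~\ref{lem:plus}, this is $O(\opt(I)\log\log\log n)$.

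It remains to implement the tests and searches in \texttt{flatten}. Each non-root internal node of the resulting parse represents a factor of a chain in $J$. It stores its numbers of arcs and items, and a deepest item in its blocks, together with the Cartesian depth of that item relative to the top of the factor. These values follow in constant time from those of the children or of the hanging chain. We compute them for the new nodes at the end of each operation of $I^+$.

The root then gives the height and the joint $p$. The other joints are found by descending according to item counts, which visits only nodes that the split will destroy.
\end{proof}

\section{External operations on top trees}\label{sec:external}

\subsection{Solid paths}

Every tree of the forest has a root vertex. A non-root vertex may have one \emph{pair}, consisting of its parent edge and one of its child edges. Regard edges as items and pairs as joints. The resulting strings are the \emph{solid paths}, and we store them using Theorem~\ref{thm:strings}.

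\begin{verbatim}
fn access(x) {
    P = the path from the root to x
    split the pair at x, if any
    split each pair at an inner vertex of P that is not two edges of P
    join the edges of P into one string, and make x the root
}
fn grab(x) {
    if x has exactly one edge xy, ignoring an edge about to be cut {
        access(y)
    }
    access(x)
}
fn expose(v)   { grab(v); mark v }
fn deexpose(v) { grab(v); unmark v
                 if the tree has an exposed vertex w { access(w) } }
fn link(u,v)   { grab(u); grab(v); make item uv; u is the root }
fn cut(uv)     { grab(u); grab(v); discard item uv; u and v are roots }
\end{verbatim}

If the test in \texttt{grab} succeeds, then $xy$ becomes a solid path by itself. In \texttt{cut}, so does $uv$. Between operations, if a tree has exposed vertices, then one of them is the root, and the path to the other one, if any, is a union of whole solid paths.

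\subsection{Building the top tree}

The \emph{bush} of a vertex $v$ is the union of the branches of the solid paths whose top end is $v$. The \emph{branch} of a solid path consists of its edges and the bushes of all its vertices except the top end. The top tree has three kinds of internal nodes.
\begin{itemize}
\item A factor of a solid path stands for its edges and the bushes of its inner vertices. A parse node whose children meet at $v$ merges one child with the bush of $v$, and then merges the result with the other child.
\item A \emph{branch node} merges a whole solid path with the bush of its bottom end.
\item The branches that make up a bush are merged by an AVL tree, its \emph{rake tree}.
\end{itemize}
Merges with an empty bush are omitted. The whole tree is the bush of the root.

A node of the first kind has no boundary vertices other than the two ends of a factor. The other nodes have none other than their top vertex and the exposed non-root vertex. So this is a top tree.

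\begin{lemma}\label{lem:build}
An operation that makes $k$ string operations takes $O((k+1)\log\Delta)$ time, plus time proportional to that spent on strings.
\end{lemma}
\begin{proof}
In \texttt{access}$(x)$, the path $P$ enters each solid path that it uses at the top end. It leaves, or stops, either at the bottom end or at a vertex whose pair is split. We find these solid paths upwards from $x$, using a pointer from the bottom end or climbing through the nodes that the split destroys.

Only the bushes of these leaving vertices and of the old root change, each by $O(1)$ insertions and deletions of branches. All but two of these vertices get a join. None of them is an inner vertex of a surviving parse node, since its pair is now new or absent. Thus surviving parse nodes stand for the same edges as before, and each of these vertices costs $O(\log\Delta)$ further time.

A node with unchanged edges can change its boundary only at an argument $x$ of the operation, and only if it contains all edges at $x$ other than the one linked or cut. At that moment these edges all belong to the bush of $x$. If there are at least two, the only such node is the root of the rake tree. If there is one, it is a solid path by itself, and the only such nodes are its leaf and branch node. We create these $O(1)$ nodes anew. The application is shown only the net change, at the end of the operation.
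\end{proof}

\subsection{Comparing with the optimum}

\begin{lemma}\label{lem:reduce}
The instance $I$ of string operations made while serving $X$ satisfies $\opt(I)=O(\OPT(X))$.
\end{lemma}
\begin{proof}
Fix an optimal execution of $X$. An argument of \texttt{access} is not interior to any node kept through that operation. For the arguments of the operation and for exposed vertices, this holds because they are boundary vertices before or after it. For the vertex $y$ in \texttt{grab}$(x)$, it holds because the boundary status of $x$ changes in every node containing $xy$, so no such node is kept.

Call a kept node $N$ \emph{disturbed} by an operation if the operation splits or joins a pair with both edges in $N$. We claim that $N$ is disturbed at most four times during its life.

Set aside the first operation on the tree of $N$ after $N$ is created. The root was an argument of \texttt{access} in the present or the previous operation on this tree. So in all later operations, neither end of a path $P$ is interior to $N$. If $P$ uses an edge of $N$, it therefore meets $N$ in exactly the path $\pi$ between the two boundary vertices of $N$. The first such access pairs up the edges of $\pi$, and no later one changes a pair at an interior vertex. At a boundary vertex, $P$ uses at most one edge of $N$. So no pair inside $N$ is joined there, and at most one is split. This gives at most $1+1+2$ disturbances.

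Between operations, parse each solid path $Q$ by restricting the optimal top tree to the edges of $Q$. This is a parse because a cluster meets $Q$ in a subpath. Its internal nodes come from the nodes $N$ that have edges of $Q$ in both children. Each $N$ serves at most one $Q$, since $Q$ must have a pair at the vertex shared by the children. If $N$ is kept and undisturbed, the parse below it is unaffected by the operation.

Suppose that an operation destroys, creates or disturbs $d$ nodes. Then the parses before and after it differ in $O(d)$ nodes, all above the unaffected ones. Moreover, the trees involved are divided into $O(d+1)$ clusters, each a single edge or a kept and undisturbed node. Every pair that is split or joined sits at a boundary vertex of one of these. So each of the at most four accesses makes $O(d+1)$ string operations.

Destroy the affected parse nodes. This leaves the strings involved in $O(d+1)$ factors. Apply Lemma~\ref{lem:batch} once per access, and then build the new parses. The cost is $O(d+1)$, which by the claim sums to $O(\OPT(X))$.
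\end{proof}

\subsection{Keeping the logarithmic bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\rho=\log\Delta+\log\log\log n$. By Theorem~\ref{thm:strings} and Lemmas~\ref{lem:build} and~\ref{lem:reduce}, our structure serves $X$ in time $O(\rho\OPT(X))$. A splay top tree serves it in time $O(m\log n)$~\cite{HRR23}. We alternate between the two, in the spirit of~\cite{DILO13}.

Keep a plain copy of the forest. Stage $j$ has a time budget of $2^j$, and uses our structure if $j$ is odd and a splay top tree if $j$ is even. It discards the previous structure and rebuilds the forest, by linking each vertex to its parent in postorder and then exposing the exposed vertices. It then serves operations until the budget runs out. An unfinished operation is retried in the next stage.

The rebuilding consists of $O(m)$ operations, and it has an execution of cost $O(m)$. Indeed, each link costs $O(1)$ if the branches at the root of each partial tree are kept in a comb. Each tree is then rebuilt at most twice for its exposed vertices. One more rebuilding, at cost $O(m)$, reaches the top trees of an optimal execution of $X$.

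So the rebuilding followed by the rest of $X$ has optimal cost $O(m+\OPT(X))=O(\OPT(X))$. An odd stage therefore finishes $X$ once its budget reaches $O(\rho\OPT(X))$, and an even stage does so once its budget reaches $O(m\log n)$. The budgets form a geometric series, and the theorem follows.
\end{proof}

Lemmas~\ref{lem:build} and~\ref{lem:reduce} use the string algorithm as a black box. Any ratio $c$ for strings would give ratio $O(\log\Delta+c)$ for top trees, so the remaining gap concerns paths alone.

\section{A lower bound}\label{sec:lower}

The argument is that of ordering by next request~\cite{Mun00,MPWZ19}.

\begin{theorem}\label{thm:lower}
Let $4\le\Delta<n$. For every randomized online top tree, there are arbitrarily long sequences $X$ of maximum degree $\Delta$ on which its expected cost is $\Omega(\log\Delta)\cdot\OPT(X)$.
\end{theorem}
\begin{proof}
Build a star with $\Delta$ leaves. In each of $r$ rounds, visit all leaves in an independent, uniformly random order. A visit exposes the leaf and then deexposes it.

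Every nonempty set of edges of the star is then a cluster. An offline algorithm can therefore start each round by building a comb in the order of the visits. Each visit moves one edge from this comb to a second comb, at cost $O(1)$. Thus $\OPT(X)=O(r\Delta)$.

In the first half of a round, the next leaf is uniform among at least $\Delta/2$ leaves, whatever the online top tree is. By Kraft's inequality, its edge has expected depth at least $\log_2(\Delta/2)$. Exposing the leaf changes the boundary of every node that contains this edge. All these nodes are destroyed, and equally many are created. The expected online cost is thus $\Omega(r\Delta\log\Delta)$, and some fixed sequence attains this.
\end{proof}

\end{document}
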